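\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\He}{{\mathcal H}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\Pe}{{\mathcal P}}
\newcommand{\Tm}{{\mathcal T}}
\newcommand{\Mp}{{\mathcal M}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\tr}{{\rm tr}\,}
\def\ha{\frac{1}{2}}
\def\pa{\partial}
\def\ra{\rightarrow}
\def\ga{\alpha}
\def\gl{\lambda}
\def\go{\omega}
\def\gs{\sigma}
\def\la{\langle}
\def\rg{\rangle}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]

\begin{document}

\title{Reeb periods and isospectral deformations of contact sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Can one hear the periods of the Reeb flow in the spectrum of a contact sub-Riemannian Laplacian?
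Colin de Verdi\`ere raises this question in \cite{CdV-22}, and asks for a rigidity theorem as a first step.
We prove such a theorem, for smooth metrics and in every dimension. It has two parts, both valid for a generic contact form:
\begin{enumerate}
\item The Reeb periods persist along every isospectral deformation.
\item If the Reeb flows are Anosov, the contact form itself is constant up to isotopy.
\end{enumerate}

Let $(M,D)$ be a closed connected co-oriented contact manifold of dimension $2n+1$. A metric $g$ on $D$ singles out a contact form $\ga_g$.
Together with a density $\mu$, it defines a Laplacian $\Delta$. An {\it isospectral deformation} is a family $(g_s,\mu_s)$, $0\leq s\leq 1$,
continuous for the $C^\infty$ topology, along which the spectrum of $\Delta$, with multiplicities, is constant. We write $\ga_s=\ga_{g_s}$.
A contact form is {\it simple} if its closed Reeb orbits, iterates included, are non degenerate and have pairwise distinct periods.
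This is a generic condition. Full definitions are in Section \ref{sec:setup}.

\begin{theo}\label{theo:main}
Consider an isospectral deformation.
\begin{enumerate}
\item Let $T$ be the period of exactly one closed Reeb orbit of $\ga_0$, and let this orbit be non degenerate. Then $T$ is a Reeb period of $\ga_s$ for every $s$.
\item If $\ga_0$ and $\ga_1$ are simple, there is a bijection between their closed Reeb orbits which preserves the period, the primitive period
and the characteristic polynomial of the linearized Poincar\'e map.
\end{enumerate}
\end{theo}
Nothing is assumed about the intermediate Reeb flows, nor about the geodesic flows.

\begin{theo}\label{theo:anosov}
Consider an isospectral deformation which is smooth in $s$, with $\ga_0$ simple.
\begin{enumerate}
\item If all the $\ga_s$ are non degenerate, each closed Reeb orbit keeps its period and the eigenvalues of its linearized Poincar\'e map.
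\item If all the Reeb flows are Anosov, there is a smooth isotopy $\psi_s$ of $M$ such that $\psi_s^\star\ga_s=\ga_0$.
In particular the Reeb flows are smoothly conjugate.
\end{enumerate}
\end{theo}
The Anosov property is open, so for small $s$ the second assertion only needs hypotheses on $\ga_0$. It is a sub-Riemannian counterpart of the theorem of
Guillemin and Kazhdan \cite{G-K-80}, with the contact form in place of the metric.

In a compact finite dimensional polynomial family of metrics, it follows that the spectrum determines the Reeb periods of a simple member up to finitely many choices
(Corollary \ref{coro:finite}). In Section \ref{sec:sl2} we allow multiple periods when the contact forms vary analytically. This covers the structure on
$\Gamma\backslash{\rm PSL}_2(\R)$ studied in \cite{CdV-22}. We do not settle the question for two isospectral metrics which are not joined by an isospectral deformation.

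\section{Motivations}

The conjecture that Reeb periods are spectral invariants appears in \cite{C-H-T-15} and, for generic metrics, in \cite{CdV-24}.
Bellini \cite{Be-26} confirmed it for irregular K-contact 3-manifolds, which have only two closed Reeb trajectories, by means of two heat invariants.
Two general approaches have been proposed in dimension 3. The first one uses the closed geodesics of lengths $l_k\sim 2\sqrt{\pi kT}$ built in \cite{CdV-22}
near a Reeb orbit of period $T$, together with Melrose's extension \cite{Me-84} of the wave trace formula \cite{D-G-75}.
The second one uses the normal form of \cite{C-H-T-18}, which sorts most eigenvalues into {\it Landau bands} \cite{CdV-24}. Each band is close to the spectrum of a Toeplitz operator,
and the trace formula of Boutet de Monvel and Guillemin \cite{B-G-81} for that operator involves the Reeb periods.
Both approaches meet the same obstacle: a particular subsequence has to be recognized inside an unlabelled set of numbers.

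We show that the lowest Landau band cannot mix with the rest of the spectrum during an isospectral deformation, so that there is no need to recognize it.
The closest earlier argument is that of Popov and Topalov \cite{P-T-12}, who use the gaps of a fixed spectrum to trap continuous families of quasi-modes.
We trap a whole band instead. This gives access to its trace formula, and hence to hyperbolic orbits.
The lowest band exists for every metric in every dimension, even though the higher Landau levels may cross.

Non trivial isospectral deformations do exist in high dimension. Take a Gordon-Wilson family $\Gamma_s\backslash G$ of non isometric two-step nilmanifolds \cite{G-W-84}.
Equip their unit cotangent bundles with the Liouville measure and the restriction to $D$ of the Sasaki metric. The representations of $G$ in $L^2(\Gamma_s\backslash G)$ are equivalent,
so the sub-Riemannian Laplacians are isospectral. By \cite{G-M-S-97} the contact forms are not isomorphic. Thus the second conclusion of Theorem \ref{theo:anosov} needs some hypothesis on the dynamics.

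\section{The setup}\label{sec:setup}

Let $\ga$ be a positive contact form for $D$, and write $d\ga(v,w)=g({\sf A}v,w)$ for $v,w\in D$. The eigenvalues of ${\sf A}$ are $\pm ib_1,\dots,\pm ib_n$ with $b_j>0$.
The sum $\sum b_j=\ha\Tr\,(-{\sf A}^2)^{1/2}$ is smooth on $M$, and we define $\ga_g$ by the normalization
\[ b_1+\dots+b_n=1. \]
For $n=1$ this is the form used in \cite{CdV-22}. The map $J={\sf A}(-{\sf A}^2)^{-1/2}$ is a $g$-orthogonal complex structure on $D$, compatible with $d\ga_g$.
We denote by $R$ the Reeb field of $\ga_g$ and by $\phi_t$ its flow.

A {\it closed orbit} $\gamma$ is a periodic trajectory together with one of its periods $T_\gamma>0$, so iterates count as different closed orbits.
Its primitive period is $T_\gamma^\#$, and $P_\gamma$ is the restriction of $d\phi_{T_\gamma}$ to $D$ at one of its points. It is {\it non degenerate} if $\det(1-P_\gamma)\neq0$.
The set of all periods is $\Pe(\ga)$. A form is non degenerate if all its closed orbits are. It then has finitely many closed orbits with period below any bound.
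Non degenerate forms are generic \cite{Bo-03}. Finitely many periods can be separated by multiplying the form by a function which is constant near each orbit, so simple forms are generic too.
Since $\ga_{fg}=f\ga_g$, the form $\ga_g$ is simple for a residual set of metrics.

The Laplacian $\Delta$ is the self-adjoint operator on $L^2(\mu)$ with quadratic form $\int_M\|df_{|D}\|_g^2\,d\mu$. We let it act on half-densities through $f\mapsto f\mu^{1/2}$, so that
the Hilbert space does not depend on $\mu$. By H\"ormander's sub-elliptic estimates, $\bigcap_N{\rm Dom}\,\Delta^N=C^\infty$, and the spectrum
$0=\gl_1\leq\gl_2\leq\cdots$ satisfies
\begin{equation}\label{equ:weyl}
\#\{j\,|\,\gl_j\leq\gl\}\leq C\la\gl\rg^d,\qquad \la\gl\rg:=1+\gl,\quad d:=2n+1.
\end{equation}
Along a deformation the quadratic forms have a common domain and vary continuously on it. Hence $(1+\Delta_s)^{-1}$ is norm continuous in $s$.
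Keeping $D$ fixed is no restriction, by Gray's theorem.

We put $\hat R=-i{\mathcal L}_R$, acting on half-densities, and $\Phi(t)=e^{-it\hat R}=\phi_{-t}^\star$.
We write $A\equiv A'$ if $A-A'$ has a smooth kernel, which is also smooth in $t$ when the operators depend on $t$.

\section{Summary of the proof}

\begin{enumerate}
\item We build an approximate projector $\Pi$ on the lowest Landau band, and we consider the {\it band trace} $\Theta(t)=\Tr(\Pi e^{-it\Delta})$.
\item We cut the spectrum into very short clusters. The trace of $\Pi$ on a cluster is almost an integer, so it cannot move during an isospectral deformation.
It follows that $\Theta$ is constant modulo $C^\infty$.
\item We compute the singularities of $\Theta$ in terms of closed Reeb orbits. This gives Theorem \ref{theo:main}.
\item An orbit can then leave its period only if another orbit takes its place. A counting argument excludes this, and the Liv\v{s}ic theorem gives Theorem \ref{theo:anosov}.
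\end{enumerate}

\section{Hermite operators}\label{sec:hermite}

This section recalls known facts. We use the form $\ga=\ga_g$.

\subsection{The model at a point}

Let $\go=d\ga_{|D_x}$, and equip $D_x$ with the measure $\go^n/n!$. Let $\Sc_x$ be the algebra of operators on $L^2(D_x)$ with kernel
\begin{equation}\label{equ:twist}
(2\pi)^{-n}e^{\frac i2\go(v,u)}\,k(u-v),\qquad k\hbox{ a Schwartz function on }D_x.
\end{equation}
For $e\in D_x\otimes{\mathbb C}$ put $\nabla_e=\pa_e-\frac i2\go(u,e)$. Let $H_x=-\sum\nabla_{e_j}^2$, the sum being over a $g$-orthonormal basis.
The Weyl transform (see \cite{Fo-89}) identifies $\Sc_x$ with the algebra of operators on $L^2(\R^n)$ with Schwartz kernel, and $H_x$ with a harmonic oscillator
with eigenvalues $\sum(2l_j+1)b_j$. The lowest of these is $1$ and is simple. The corresponding projector $p_x\in\Sc_x$ is given by
$k(u)=e^{-\go(u,Ju)/4}$, and
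\begin{equation}\label{equ:annih}
\nabla_Z\,p_x=0\quad\hbox{if}\quad JZ=-iZ.
\end{equation}
In the same picture $H_x-1+p_x$ is globally elliptic and invertible. Therefore left and right multiplication by $G_x=(H_x-1)^{-1}(1-p_x)$ preserve $\Sc_x$,
smoothly in $x$ and continuously in $g$.

If $L:D_x\ra D_y$ is symplectic, $L_\sharp$ denotes the unitary map $F\mapsto F\circ L^{-1}$.

\subsection{The calculus}

In a Darboux chart we have $\ga=dz+\ha\go(u,du)$ with $(u,z)\in\R^{2n}\times\R$, and $R=\pa_z$. An operator belongs to $\He^m$, $m\in\Z$, if its kernel is smooth off the diagonal and is given in such charts,
up to a smooth function, by
\begin{equation}\label{equ:kernel}
A(x,y)=\frac1{(2\pi)^{n+1}}\int_0^\infty e^{i\tau\left(z-w+\ha\go(v,u)\right)}\,k\big(x,\sqrt\tau(u-v),\tau\big)\,\tau^n\,d\tau .
\end{equation}
Here $x=(u,z)$ and $y=(v,w)$. The function $k$ is a symbol in $\tau$ with values in the Schwartz space, it vanishes for $\tau\leq1$, and
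$k\sim\sum_{j\geq0}\tau^{(m-j)/2}k_j(x,\cdot)$. The principal symbol $\gs_m(A)_x\in\Sc_x$ is the operator (\ref{equ:twist}) defined by $k_0(x,\cdot)$.

These are Hermite operators in the sense of Boutet de Monvel \cite{BdM-74}. They form the positive Hermite ideal of the Heisenberg calculus.
We use the following properties, for which we refer to \cite{B-Gr-88,E-M-98,Ep-04}.
\begin{itemize}
\item We have $\He^m\He^{m'}\subset\He^{m+m'}$ and $(\He^m)^\star=\He^m$. The symbol respects products and adjoints. It maps $\He^m$ onto the smooth sections of $\Sc$, with kernel $\He^{m-1}$.
\item Asymptotic sums exist, and $\bigcap_m\He^m$ consists of the smoothing operators. Elements of $\He^0$ are bounded on all Sobolev spaces.
\item Composing on either side with a function $f$, a vector field $X$ tangent to $D$, or $\hat R$ raises the order by $0$, $1$ or $2$ respectively.
It composes the symbol with $f(x)$, $\nabla_{X(x)}$ or $1$. In particular $\Delta$ has order $2$ and symbol $H_x$.
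\item The classes $\He^m$ depend only on the co-oriented distribution $D$. A change of contact form acts on symbols by a dilation of $D_x$ and a positive factor.
If $\phi$ preserves $\ga$ and $L=d\phi_{|D_x}$, the symbol of $\phi^\star A(\phi^{-1})^\star$ at $x$ is $L_\sharp^{-1}\gs_m(A)_{\phi(x)}L_\sharp$.
\item All of this holds for families depending continuously, or smoothly, on a parameter in a compact interval.
\end{itemize}

\section{The projector $\Pi$}

The construction below is the usual one for adiabatic projectors, as in \cite{N-S-04}. Related Landau projectors occur in \cite{Ch-20,Ben-25}.

\begin{prop}\label{prop:proj}
There is a self-adjoint $\Pi\in\He^0$ with symbol $p$ such that $\Pi^2\equiv\Pi$ and $[\Delta,\Pi]\equiv0$. On any open set it is unique modulo smoothing operators.
Along a deformation, $\Pi_s$ can be chosen norm continuous in $s$, with the kernels of $\Pi_s^2-\Pi_s$ and $[\Delta_s,\Pi_s]$ bounded in $C^\infty(M\times M)$.
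\end{prop}
{\it Proof.--} Suppose that $\Pi\in\He^0$ is self-adjoint with symbol $p$, and that for some $j\geq1$
\begin{equation}\label{equ:ind}
E:=\Pi^2-\Pi\in\He^{-j},\qquad F:=[\Delta,\Pi]\in\He^{2-j}.
\end{equation}
For $j=1$, any self-adjoint operator with symbol $p$ will do. We pass from $j$ to $j+1$ by two corrections in $\He^{-j}$.

First replace $\Pi$ by $3\Pi^2-2\Pi^3=\Pi+(1-2\Pi)E$. Then $E$ becomes $E^2(4E-3)\in\He^{-j-1}$, while $F$ stays in $\He^{2-j}$.
Let $f$ be the symbol of the new $F$. We have $f^\star=-f$. The identity $F\Pi+\Pi F-F=[\Delta,E]\in\He^{1-j}$ gives $fp+pf=f$, that is $f=(1-p)fp+pf(1-p)$. Hence
\[ c:=pfG-Gfp\quad\hbox{satisfies}\quad c^\star=c,\quad pc+cp=c,\quad [H,c]=-f. \]
Adding to $\Pi$ a self-adjoint element of $\He^{-j}$ with symbol $c$, we get (\ref{equ:ind}) for $j+1$.

Every step is continuous in $s$. An asymptotic sum gives a continuous family $\Pi_s$ whose two errors are bounded in every $\He^{-j}$, hence in $C^\infty(M\times M)$.

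If two solutions differ on an open set by an element of $\He^{-j}$, $j\geq 1$, with symbol $c$, then $pc+cp=c$ and $[H,c]=0$ there. This forces $c=0$, and uniqueness follows.
\hfill$\square$

\medskip
For an orthonormal eigenbasis $(\varphi_j)$ of $\Delta$, we define the tempered distribution
\[ \Theta(t)=\Tr\big(\Pi e^{-it\Delta}\big)=\sum_j w_j\,e^{-it\gl_j},\qquad w_j=\la\Pi\varphi_j,\varphi_j\rg . \]

\section{Rigidity of the band trace}

The weights $w_j$ involve the eigenfunctions, so $\Theta$ is not a priori a spectral quantity. The following result is the key step. It needs no dynamical hypothesis.

\begin{theo}\label{theo:band}
Along an isospectral deformation, $\Theta_s-\Theta_0\in C^\infty(\R)$ for all $s$.
\end{theo}
{\it Proof.--} All estimates below are uniform in $s$. Fix an integer $r\geq 0$ and $K>3d+r$.
Cut the sequence of indices between $j$ and $j+1$ whenever $\gl_{j+1}-\gl_j\geq\la\gl_j\rg^{-K}$. We call the pieces {\it clusters}. They do not depend on $s$.
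Let $\gl_I$ be the smallest eigenvalue in the cluster $I$. By (\ref{equ:weyl}), for $j\in I$,
\begin{equation}\label{equ:diam}
0\leq \gl_j-\gl_I\leq\sum_{\gl_k\geq\gl_I}\la\gl_k\rg^{-K}\leq C\la\gl_I\rg^{d-K},\qquad\hbox{and so}\quad \#I\leq C\la\gl_I\rg^d .
\end{equation}
Let $E_I(s)$ be the spectral projector of $\Delta_s$ for the cluster $I$. It is the integral of the resolvent over a fixed contour, so it is norm continuous in $s$.

If $j$ and $k$ lie in different clusters, then $|\gl_j-\gl_k|\geq\la\gl_j\rg^{-K}\la\gl_k\rg^{-K}$. On the other hand, Proposition \ref{prop:proj} gives, for every $N$,
\[ (\gl_k-\gl_j)\la\Pi_s\varphi_j,\varphi_k\rg=\la[\Delta_s,\Pi_s]\varphi_j,\varphi_k\rg=O\big(\la\gl_j\rg^{-N}\la\gl_k\rg^{-N}\big). \]
Dividing by $\gl_k-\gl_j$ and summing the squares, we get $\|(1-E_I)\Pi_sE_I\|=O(\la\gl_I\rg^{-\infty})$. The Hermitian matrix $\Pi_I=E_I\Pi_sE_I$ therefore satisfies
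\[ \Pi_I^2-\Pi_I=E_I(\Pi_s^2-\Pi_s)E_I-E_I\Pi_s(1-E_I)\Pi_sE_I=O\big(\la\gl_I\rg^{-\infty}\big). \]
Each of its eigenvalues is within $O(\la\gl_I\rg^{-\infty})$ of $0$ or $1$. So its trace $w_I(s)=\sum_{j\in I}w_j(s)$ is within $O(\la\gl_I\rg^{-\infty})$ of an integer.
As $w_I$ is continuous on $[0,1]$, this integer does not depend on $s$ once $\gl_I$ is large. Hence
\begin{equation}\label{equ:integer}
w_I(s)-w_I(0)=O\big(\la\gl_I\rg^{-\infty}\big).
\end{equation}
The contribution of $I$ to $\Theta_s-\Theta_0$ is
\[ \big(w_I(s)-w_I(0)\big)e^{-it\gl_I}+\sum_{j\in I}\big(w_j(s)-w_j(0)\big)\big(e^{-it\gl_j}-e^{-it\gl_I}\big). \]
The $w_j$ are bounded. By (\ref{equ:diam}) and (\ref{equ:integer}), the $C^r$ norm of this contribution on a bounded interval is $O(\la\gl_I\rg^{2d+r-K})$.
This is summable over $I$ by (\ref{equ:weyl}). Thus $\Theta_s-\Theta_0$ is of class $C^r$, and $r$ was arbitrary.
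\hfill$\square$

\section{Singularities of the band trace}

The next statement is a form of the trace formula of \cite{B-G-81}. We prove it directly, because we need it for $\Pi$ in any dimension and because Section \ref{sec:sl2} uses the way its coefficients are obtained.

\begin{prop}\label{prop:trace}
On $]0,+\infty[$, the singular support of $\Theta$ is contained in $\Pe(\ga)$. If all closed orbits of period $T$ are non degenerate, and if $\chi\in C_0^\infty(\R)$ is supported close enough to $T$, then
\[ \lim_{\gl\ra+\infty}e^{-i\gl T}\int\chi(t)e^{it\gl}\,\Theta(t)\,dt=\chi(T)\sum_{T_\gamma=T}c_\gamma,\qquad
|c_\gamma|=\frac{T_\gamma^\#}{|\det(1-P_\gamma)|^{1/2}}. \]
\end{prop}

\subsection{The Laplacian on the lowest band}

\begin{lemm}\label{lemm:B}
The operator $B:=(\Delta-\hat R)\Pi$ belongs to $\He^0$.
\end{lemm}
{\it Proof.--} Commuting (\ref{equ:kernel}) with $\pa_z$ only differentiates $k$ in its first argument, so $[\hat R,\Pi]\in\He^0$. Hence
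$(1-\Pi)B\equiv-(1-\Pi)[\hat R,\Pi]\in\He^0$.

It remains to treat $\Pi B$. Take a local $g$-orthonormal frame $(e_j,Je_j)$ of $D$ and put $Z_j=e_j+iJe_j$, so that $JZ_j=-iZ_j$. Our normalization reads
$\sum\ga([e_j,Je_j])=-\sum d\ga(e_j,Je_j)=-1$. So $\sum Z_j^\star Z_j$ equals $\Delta-\hat R$ up to a complex vector field tangent to $D$ and a function.
Using a partition of unity, we can write globally
\[ \Delta-\hat R=\sum_\nu Z_\nu^\star Z_\nu+Z'+(Z'')^\star+f, \]
where $f$ is a function and the finitely many fields $Z_\nu,Z',Z''$ satisfy $JZ=-iZ$. For such a field, (\ref{equ:annih}) gives $Z\Pi\in\He^0$, and hence $\Pi Z^\star\in\He^0$.
Therefore $\Pi(\Delta-\hat R)\Pi\in\He^0$.
\hfill$\square$

\subsection{The propagator}

\begin{lemm}\label{lemm:prop}
On any compact time interval, $U(t):=\Pi e^{-it\Delta}\equiv\Phi(t)A(t)$, where $A(t)$ is a smooth family in $\He^0$. Its symbol $a(t,x)$ solves
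\begin{equation}\label{equ:transport}
i\pa_ta=L_\sharp^{-1}\,\gs_0(B)_{\phi_t(x)}\,L_\sharp\;a,\qquad a(0,x)=p_x,\qquad L=(d\phi_t)_{|D_x}.
\end{equation}
The operators $W(t,x)=L_\sharp\,a(t,x)$ satisfy
\begin{equation}\label{equ:cocycle}
W^\star W=p_x,\quad WW^\star=p_{\phi_t(x)},\quad W(t+t',x)=W(t',\phi_t(x))\,W(t,x).
\end{equation}
\end{lemm}
{\it Proof.--} The family $B(t)=\Phi(-t)B\Phi(t)$ is smooth in $\He^0$. We solve $i\pa_tA\equiv B(t)A$ with $A(0)=\Pi$ order by order.
At each order we meet Equation (\ref{equ:transport}), with a source term after the first step. Its Dyson series converges in the space of smooth sections of $\Sc$.
Indeed a Schwartz seminorm of a product is bounded by seminorms of the two outer factors times the operator norms of the others.

Since $(\hat R+B)\Pi\equiv\Pi\Delta$, both $U(t)$ and $\Phi(t)A(t)$ solve $i\pa_tX\equiv(\hat R+B)X$ with $X(0)=\Pi$. On each Sobolev space, $-i(\hat R+B)$ is a bounded perturbation of the generator of $\Phi$,
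so it generates a group. By Duhamel's formula, $U(t)\equiv\Phi(t)A(t)$.

Duhamel's formula also gives $[\Pi,e^{-it\Delta}]\equiv0$. Hence $U^\star U\equiv UU^\star\equiv\Pi$ and $U(t+t')\equiv U(t')U(t)$. Taking symbols, we get (\ref{equ:cocycle}).
\hfill$\square$

\subsection{Proof of Proposition \ref{prop:trace}}

Modulo a smooth function, $\Theta(t)=\int_MA(t)(\phi_{-t}(x),x)\,dx$ in the sense of distributions, where $dx=|\ga\wedge d\ga^n|/n!$.
The integrand is smooth wherever $\phi_{-t}(x)\neq x$. This proves the first assertion.

For the second one, there are finitely many closed orbits of period $T$, and only their neighbourhoods contribute. Insert a partition of unity, and consider one of its terms $\rho$, supported in a small
Darboux chart in which the orbit $\gamma$ is $\{u=0\}$. Since $\phi_{-T}$ preserves $\pa_z$, we have for $t$ near $T$
\[ \phi_{-t}(u,z)=\big(\kappa(u),\,z+h(u)+T-t\big),\qquad\kappa(0)=0,\quad h(0)=0, \]
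with $Q:=d\kappa(0)=P_\gamma^{-1}$. Invariance of $\ga$ gives $dh=\ha\go(u,du)-\ha\go(\kappa,d\kappa)=O(|u|^2)$. The phase in (\ref{equ:kernel}) is thus $\tau(T-t+S(u))$, where
\[ S(u)=h(u)+\ha\go(u,\kappa(u))=\ha\go(u,Qu)+O(|u|^3). \]
The contribution of $\rho$ to $\int\chi e^{it\gl}\Theta\,dt$ is, up to $O(\gl^{-\infty})$,
\begin{equation}\label{equ:osc}
\frac{e^{i\gl T}}{2\pi}\int\!\!\int e^{i\eta(T-t)}\chi(t)\,m(t,\gl+\eta)\,dt\,d\eta .
\end{equation}
Here $m(t,\tau)=0$ for $\tau\leq1$, and otherwise
\[ m(t,\tau)=\Big(\frac\tau{2\pi}\Big)^n\int\rho(x)\,e^{i\tau S(u)}\,k\big(t;\phi_{-t}(x),\sqrt\tau(\kappa(u)-u),\tau\big)\,du\,dz . \]
Non degeneracy gives $|\kappa(u)-u|\geq c|u|$ on the support of $\rho$. Replace $u$ by $u/\sqrt\tau$ and use the rapid decay of $k$.
Then $m$ and all its $t$-derivatives are bounded, and they converge as $\tau\ra+\infty$ by dominated convergence. The $t$-integral in (\ref{equ:osc}) is $O((1+|\eta|)^{-2})$ uniformly in $\gl$.
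So $e^{-i\gl T}$ times (\ref{equ:osc}) tends to $\chi(T)\,m(T,+\infty)$, where
\begin{eqnarray*}
m(T,+\infty)&=&\int\rho(0,z)\left[(2\pi)^{-n}\int e^{\frac i2\go(u,Qu)}\,k_0\big(T;(0,z),Qu-u\big)\,du\right]dz .
\end{eqnarray*}
The bracket is the integral over the diagonal of the kernel of $W(T,x)=(P_\gamma)_\sharp\,a(T,x)$ at $x=(0,z)$. We denote it by $\tr W(T,x)$.

By (\ref{equ:cocycle}), $W(t,x)W(T,x)=W(T,\phi_t(x))W(t,x)$. Lemma \ref{lemm:char} in the Appendix then shows that $\tr W(T,x)$ is constant along $\gamma$, with modulus $|\det(1-P_\gamma)|^{-1/2}$.
Summing over the partition of unity, we get the result with
\begin{equation}\label{equ:c}
c_\gamma=T_\gamma^\#\;\tr W(T_\gamma,x),\qquad x\in\gamma .
\end{equation}
\hfill$\square$

\section{Persistence of the periods}

{\it Proof of Theorem \ref{theo:main}.--} Under the first hypothesis, the limit in Proposition \ref{prop:trace} for $\Theta_0$ is not zero when $\chi(T)\neq0$. So $T$ is in the singular support of $\Theta_0$.
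By Theorem \ref{theo:band} it is in that of $\Theta_s$, and hence $T\in\Pe(\ga_s)$.

If $\ga_0$ and $\ga_1$ are simple, we apply this in both directions and get $\Pe(\ga_0)=\Pe(\ga_1)$. Match the closed orbits which have the same period.
This bijection commutes with iteration, because the $m$-th iterate of $\gamma$ is the only orbit of period $mT_\gamma$. So it preserves primitive periods.
By Theorem \ref{theo:band} it preserves the numbers $c_\gamma$, and therefore $|\det(1-P_\gamma^m)|$ for all $m\geq1$.
A theorem of Fried \cite{Fr-88} says that a real monic reciprocal polynomial, none of whose roots $\xi_i$ is a root of unity, is determined by the numbers $|\prod_i(1-\xi_i^m)|$, $m\geq1$.
It applies to the characteristic polynomial of the symplectic map $P_\gamma$.
\hfill$\square$

\begin{coro}\label{coro:finite}
Fix $\mu$. Let $g_q$ be metrics whose dual metrics depend polynomially on a parameter $q$ in an open set $\Omega\subset\R^N$, and let $\Omega_0\subset\Omega$ be compact.
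Then only finitely many sets $\Pe(\ga_{g_q})$ occur among the $q\in\Omega_0$ for which $\Delta_q$ has a given spectrum and $\ga_{g_q}$ is simple.
\end{coro}
{\it Proof.--} Let $X\subset\Omega$ be the closed set of parameters with the given spectrum, and let $q_0\in X$. In the sense of forms,
$1+\Delta_q=(1+\Delta_{q_0})^{1/2}\beta(q)(1+\Delta_{q_0})^{1/2}$, where $\beta$ is a polynomial with bounded operator coefficients and $\beta(q_0)=1$.
By (\ref{equ:weyl}), the functions $\Tr\,(1+\Delta_q)^{-m}$, $m>d$, are therefore holomorphic on a common complex neighbourhood of $q_0$.
Their values determine the spectrum. So $X$ is a real analytic set, and is locally path connected. Only finitely many of its path components meet $\Omega_0$, and Theorem \ref{theo:main} applies in each of them.
\hfill$\square$

\section{Rigidity of the Reeb flow}\label{sec:flow}

Let $\ga_s$ be a smooth family of non degenerate contact forms for $D$, and write $\pa_s\ga_s=f_s\ga_s$. By the implicit function theorem, each closed orbit has a unique local continuation $\gamma_s$.
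Reeb orbits are critical points of the action $\int\ga_s$, so the period $T_\gamma(s)$ satisfies
\begin{equation}\label{equ:var}
T_\gamma'(s)=\int_{\gamma_s}f_s\,dt,\qquad |T_\gamma'(s)|\leq\sup|f|\cdot T_\gamma(s).
\end{equation}
Periods thus stay bounded above and below, and by compactness the continuation exists on all of $[0,1]$. In this way the closed orbits of every $\ga_s$ are labelled by those of $\ga_0$.

For $s>0$, several orbits could have the same period and cancel in Proposition \ref{prop:trace}. Such orbits would be free to move. The next lemma shows that there are none.

\begin{lemm}\label{lemm:count}
If $\ga_0$ is simple and $\Pe_0:=\Pe(\ga_0)$ is contained in $\Pe(\ga_s)$ for all $s$, then every function $T_\gamma(s)$ is constant.
\end{lemm}
{\it Proof.--} Fix $C>\sup|f|$. By (\ref{equ:var}), each function $e^{Cs}T_\gamma(s)$ is strictly increasing. Fix $s_1\in\,]0,1]$ and $l>0$, and put $l'=e^{Cs_1}l$. The set
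\[ {\mathcal O}=\{\gamma\,|\,T_\gamma(0)\leq l'\} \]
contains all $\gamma$ with $T_\gamma(s_1)\leq l$. Since $\ga_0$ is simple, it has $\#(\Pe_0\cap\,]0,l'])$ elements.

For $T\in\Pe_0\cap\,]l,l']$, define $s_T\in[0,s_1[$ by $e^{Cs_T}T=l'$. By hypothesis there is an orbit $\gamma_T$ with $T_{\gamma_T}(s_T)=T$.
The increasing function $e^{Cs}T_{\gamma_T}(s)$ takes the value $l'$ exactly at $s=s_T$. So the orbits $\gamma_T$ are pairwise distinct, belong to ${\mathcal O}$, and satisfy $T_{\gamma_T}(s_1)>l$.
Removing them from ${\mathcal O}$, we find
\[ \#\{\gamma\,|\,T_\gamma(s_1)\leq l\}\leq\#(\Pe_0\cap\,]0,l]). \]
But each element of $\Pe_0\cap\,]0,l]$ is a period of $\ga_{s_1}$, and this uses up all the orbits counted on the left. As $l$ and $s_1$ are arbitrary, every $T_\gamma$ takes its values in the discrete set $\Pe_0$.
Being continuous, it is constant.
\hfill$\square$

\begin{lemm}\label{lemm:moser}
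If all the Reeb flows are Anosov and all the $T_\gamma(s)$ are constant, there is a smooth isotopy $\psi_s$ with $\psi_s^\star\ga_s=\ga_0$.
\end{lemm}
{\it Proof.--} The argument is the classical one of \cite{G-K-80,L-M-M-86}. The flows preserve a volume and $M$ is connected, so they are transitive.
By (\ref{equ:var}), $f_s$ has integral zero on every closed orbit of $R_s$. For a smooth family of transitive Anosov fields and a smooth family of functions with this property,
the Liv\v{s}ic theorem of \cite{L-M-M-86}, Section 2, gives a function $u_s(x)$, smooth in $(s,x)$, such that $R_su_s=-f_s$.
Let $X_s$ be the contact vector field with $\ga_s(X_s)=u_s$. Then ${\mathcal L}_{X_s}\ga_s=(R_su_s)\ga_s=-\pa_s\ga_s$, so the isotopy generated by $X_s$ satisfies $\pa_s(\psi_s^\star\ga_s)=0$.
\hfill$\square$

\medskip
{\it Proof of Theorem \ref{theo:anosov}.--} The first part of Theorem \ref{theo:main} gives the hypothesis of Lemma \ref{lemm:count}. So all periods are constant, and every $\ga_s$ is simple.
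The second part of Theorem \ref{theo:main} then shows that the eigenvalues are constant. Closed orbits of an Anosov flow are non degenerate, so Lemma \ref{lemm:moser} gives the last assertion.
\hfill$\square$

\section{Multiple periods and $\Gamma\backslash{\rm PSL}_2(\R)$}\label{sec:sl2}

The contact form of a Riemannian geodesic flow is never simple, since closed geodesics have two orientations. The second part of \cite{CdV-22} is about such an example.
There $M=\Gamma\backslash{\rm PSL}_2(\R)$, with $\Gamma$ a torsion free co-compact lattice. The invariant vector fields given by the two standard nilpotent matrices form an orthonormal frame of $D$, and we take for $\mu$ the Haar measure.
The Reeb flow is, up to a constant speed, the geodesic flow of the hyperbolic surface defined by $\Gamma$.

\begin{theo}\label{theo:analytic}
Consider an isospectral deformation such that $\ga_s(x)$ is real analytic in $(s,x)$ and all the Reeb flows are Anosov. Assume that one of the following holds:
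\begin{enumerate}
\item $(M,D,g_0,\mu_0)$ is the above structure on $\Gamma\backslash{\rm PSL}_2(\R)$;
\item $\mu_0$ lies in a certain residual set of densities, which depends only on $g_0$.
\end{enumerate}
Then $\psi_s^\star\ga_s=\ga_0$ for a smooth isotopy $\psi_s$.
\end{theo}
{\it Proof.--} We first check that, at $s=0$,
\begin{equation}\label{equ:nc}
\hbox{no non empty sum of $c_\gamma$'s over orbits of a common period vanishes.}
\end{equation}

In the first case, left translations give local isometries which preserve the frame and $\mu_0$, and which send any point to any other.
By the local uniqueness in Proposition \ref{prop:proj}, $\gs_0(B)$ is constant in the invariant frame. So is $d\phi_t$. By (\ref{equ:transport}) and (\ref{equ:c}), the non zero number
$c_\gamma/T_\gamma^\#$ then depends only on $T_\gamma$, and (\ref{equ:nc}) follows.

In the second case, replace $\mu$ by $e^{2h}\mu$. This adds the potential $V=-e^{-h}\Delta e^h$ to $\Delta$. Since $[V,\Pi]\in\He^{-1}$, the old $\Pi$ satisfies (\ref{equ:ind}) with $j=3$ for the new operator.
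So $\Pi$ changes by an element of $\He^{-3}$, and $\gs_0(B)$ changes by $Vp$. By (\ref{equ:transport}), $c_\gamma$ is multiplied by $\exp(-i\int_\gamma V\,dt)$.
Distinct closed orbits of the same period are disjoint. Take $h$ supported near one of them, and equal there to $\varepsilon$ times the square of a Riemannian distance to it.
This rotates the corresponding $c_\gamma$ by an angle which is a non zero multiple of $\varepsilon$, and does not change the others.
Each of the countably many conditions in (\ref{equ:nc}) is thus open and dense in $\mu$.

Now let $\gamma_1,\dots,\gamma_r$ be the orbits of a given period $T$ at $s=0$. For small $s$, their continuations are the only orbits with period near $T$.
By (\ref{equ:transport}) and (\ref{equ:c}) the $c_{\gamma_i}(s)$ are continuous, so their non empty partial sums are still non zero.
By Proposition \ref{prop:trace}, each $T_{\gamma_i}(s)$ is in the singular support of $\Theta_s$. By Theorem \ref{theo:band}, it lies in the discrete set $\Pe(\ga_0)$.
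So $T_{\gamma_i}(s)=T$ for small $s$, and then for all $s$ by analyticity. We conclude with Lemma \ref{lemm:moser}.
\hfill$\square$

\appendix
\section{The metaplectic character}

The following is a version of the classical formula for the character of the metaplectic representation. We keep the notations of Section \ref{sec:hermite}.

\begin{lemm}\label{lemm:char}
Let $P$ be a symplectic map of $D_x$ with $\det(1-P)\neq0$. Let $W=P_\sharp a$, with $a\in\Sc_x$ and $W^\star W=WW^\star=p_x$. Then $\tr W:=\int W(u,u)\,du$ has modulus $|\det(1-P)|^{-1/2}$.

Let $(P',W')$ be similar data at $y$. Let $W_1=L_\sharp a_1$, with $a_1\in\Sc_x$ and $L:D_x\ra D_y$ symplectic.
If $W_1=p_yW_1p_x\neq0$, $LP=P'L$ and $W_1W=W'W_1$, then $\tr W=\tr W'$.
\end{lemm}
{\it Proof.--} The magnetic translations $\Tm_bF(u)=e^{\frac i2\go(b,u)}F(u-b)$ commute with $\Sc_x$ and satisfy
\[ \Tm_b\Tm_{b'}=e^{\frac i2\go(b,b')}\Tm_{b+b'},\qquad L_\sharp\Tm_b=\Tm_{Lb}L_\sharp . \]
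They act irreducibly on the range of $p_x$, which is the Bargmann space. On Schwartz functions, define the weakly convergent integral
\[ \Mp_P=(2\pi)^{-n}\int_{D_x}\Tm_{-b}\Tm_{Pb}\,db . \]
With $N=(P-1)^{-1}$, its kernel is $(2\pi)^{-n}|\det N|\,e^{i\Psi(u,v)}$, where
\[ \Psi(u,v)=\ha\go(u,v)-\ha\go\big(N(u-v),u-v\big). \]
The $\go$-adjoint of $N$ is $-PN=-1-N$, so the part of $\Psi$ which is bilinear in $(u,v)$ is $\go(PNu,v)$. By Plancherel's theorem, $\Mp_P$ is $|\det N|^{1/2}$ times a unitary operator.

The operator $\Mp_P$ commutes with $p_x$, and a translation of the variable gives $\Mp_P\Tm_{Pb}=\Tm_b\Mp_P$. Since $W\Tm_b=\Tm_{Pb}W$, Schur's lemma gives $\Mp_PW=c\,p_x$, and $|c|=|\det N|^{1/2}$.
To find $c$, use the unit vector $F_0=(2\pi)^{-n/2}e^{-\go(u,Ju)/4}$. As $p_x(\cdot,b)=(2\pi)^{-n/2}\Tm_bF_0$ and $W=p_xWp_x$,
\[ c=\la\Mp_PWF_0,F_0\rg=(2\pi)^{-n}\int\la W\Tm_bF_0,\Tm_bF_0\rg\,db=\tr W . \]
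For the last assertion, note that $W_1\Mp_P=\Mp_{P'}W_1$. Hence $(\tr W)\,W_1=W_1\Mp_PW=\Mp_{P'}W'W_1=(\tr W')\,W_1$.
\hfill$\square$

\end{document}
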